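# Viscosity from disorder: the Burgers and KdV–Burgers limits of the random FPUT chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-wave dynamics of the Fermi–Pasta–Ulam–Tsingou chain with independent, identically distributed masses and springs. For a fixed distribution, waves of length $1/\varepsilon$ and amplitude $\varepsilon$ follow two viscous Burgers equations, in a random travel-time coordinate, for times of order $\varepsilon^{-2}$. The chain conserves energy, and the viscosity comes from backscattering. Our estimates are uniform in the variance $\sigma^2$ of the disorder. They show that the classical KdV approximation holds if and only if $\sigma^2=o(\varepsilon)$, and that KdV–Burgers equations govern the critical regime. The bounds hold on the whole lattice, with an optimal exponent in local mean square.

## 1. Introduction

Consider the chain
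$$
\dot q_j=p_{j+1}-p_j,\qquad m_j\dot p_j=V_j'(q_j)-V_{j-1}'(q_{j-1}),\qquad j\in\mathbb Z. \tag{1.1}
$$
Which equations govern its small, long waves when the coefficients are i.i.d.?

### 1.1 Previous results

For constant coefficients, Schneider and Wayne [SW] proved that waves of length $1/\varepsilon$ and amplitude $\varepsilon^2$ follow two KdV equations for times of order $\varepsilon^{-3}$. This was extended to periodic coefficients in [GMWZ]. Recent work treats rough data [KL] and longer times [HJ] for the homogeneous chain.

For random chains, the best rigorous long-wave results I know are due to McGinnis and Wright.

- For i.i.d. coefficients, they justified the wave equation for the *linear* chain for times of order $\varepsilon^{-1}$ [MW1].
- They justified KdV for the nonlinear chain under a "transparency" condition: $m_j-1$ is the discrete Laplacian of an i.i.d. sequence [MW2]. This condition suppresses backscattering. They left the nonlinear i.i.d. case open, observed attenuation numerically, and expected KdV to fail there.

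Hupkes, McGinnis, Westdorp and Wright [HMWW] derived the attenuation of solitary waves by i.i.d. springs through a formal expansion. The long-time homogenization theory of [BG, DGR] concerns linear waves.

For linear layered media, the spreading of a pulse front is the subject of the O'Doherty–Anstey theory [OA]. Limit theorems for the front are proved in [CF, FGPS]. For nonlinear water waves over a random bottom, Burgers-type equations for the front were derived by asymptotic analysis in [FGN, GMN]. The form of our limit equations was therefore predicted. To my knowledge, those derivations do not bound the error for solutions of the full nonlinear system.

### 1.2 Results

Fix $M\ge2$. We make the following assumption.

**(H)** The sequences $(m_j)$ and $(V_j)$ are each i.i.d. and are independent of one another. The potentials are $C^4$, with $V_j(0)=V_j'(0)=0$ and $|V_j'''|+|V_j''''|\le M$ on $[-1/M,1/M]$. With $c_j=1/V_j''(0)$ and
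$$\sigma^2=\operatorname{Var}m_j+\operatorname{Var}c_j,$$
we have
$$m_j,c_j\in[1/M,M],\qquad \mathbb Em_j=\mathbb Ec_j=1,\qquad |m_j-1|,\ |c_j-1|\le M\sigma .$$

The conditions on the means are a choice of units. The distribution may depend on $\varepsilon$. For a fixed distribution, the last condition holds automatically after enlarging $M$. Put $\beta_j=\frac12c_j^3V_j'''(0)$ and $\beta=\mathbb E\beta_j$.

We interlace velocities and forces by setting
$$
u_{2j}=-p_j,\quad u_{2j+1}=V_j'(q_j),\qquad \rho_{2j}=m_j,\quad \rho_{2j+1}=c_j .
$$
The *travel time* is defined by
$$\tau_0=0,\qquad \tau_{n+1}-\tau_n=\tfrac14(\rho_n+\rho_{n+1}).$$
Up to a bounded term, $\tau_n-n/2$ is a centered random walk.

Choose an amplitude $\delta$ with
$$
M^{-1}\le \frac{\delta}{\varepsilon^2+\sigma^2\varepsilon}\le M,\qquad\text{and put}\quad a=\frac{\varepsilon^2}{24\delta},\quad \nu=\frac{\sigma^2\varepsilon}{8\delta}. \tag{1.2}
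$$
Given real Schwartz functions $A_0,B_0$, let $A(y,T)$ and $B(y,T)$ be the solutions with these initial data of
$$
A_T+\beta AA_y+aA_{yyy}=\nu A_{yy},\qquad B_T-\beta BB_y-aB_{yyy}=\nu B_{yy}. \tag{1.3}
$$
Define
$$
U_n(t)=\delta A\big(\varepsilon(\tau_n-t),\varepsilon\delta t\big)+(-1)^{n+1}\delta B\big(\varepsilon(\tau_n+t),\varepsilon\delta t\big). \tag{1.4}
$$
We write $\|\cdot\|_2$ and $\|\cdot\|_\infty$ for the norms of $\ell^2(\mathbb Z)$ and $\ell^\infty(\mathbb Z)$.

**Theorem 1.** Fix $M,A_0,B_0$ and $T_0,\gamma,N>0$. There are $\varepsilon_0,C>0$ such that, whenever $\varepsilon<\varepsilon_0$ and (H) and (1.2) hold, the following is true with probability at least $1-\varepsilon^N$. Every solution of (1.1) with
$$
\zeta:=\big\|q(0)-\delta c\,(A_0+B_0)(\varepsilon\,\cdot)\big\|_2+\big\|p(0)-\delta(B_0-A_0)(\varepsilon\,\cdot)\big\|_2\le\delta
$$
is global and has these properties.

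**(a)** For $0\le t\le t_*:=T_0/(\varepsilon\delta)$, we have $u=U+Z+E$ with
$$
\|Z(t)\|_\infty\le \varepsilon^{-\gamma}\delta^{3/2},\qquad \|E(t)\|_2\le\varepsilon^{-1/2-\gamma}\delta^{3/2}+C\zeta .
$$

**(b)** For $0\le t\le t_*$,
$$\|u(t)-U(t)\|_\infty\le\varepsilon^{-\gamma}\delta^{7/6}+C\zeta .$$

**(c)** Suppose $\zeta=0$, $(A_0,B_0)\ne0$ and $\nu\ge\nu_0>0$, and let $\varepsilon_0,C$ also depend on $\nu_0$. On some interval of $\lceil1/\varepsilon\rceil$ sites, the root mean square of $u(t_*)-U(t_*)$ is at least $\delta^{3/2}/C$.

When $\zeta=0$, part (a) bounds this root mean square by $2\varepsilon^{-\gamma}\delta^{3/2}$ on every such interval. Thus the exponent $3/2$ is optimal. I do not claim that $7/6$ is optimal.

In both corollaries we take $\zeta=0$.

**Corollary 2 (fixed disorder).** Fix a distribution with $\sigma>0$ and take $\delta=\varepsilon$. Define $U$ by (1.4), using the solutions of the viscous Burgers equations
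$$
A_T+\beta AA_y=\tfrac{\sigma^2}{8}A_{yy},\qquad B_T-\beta BB_y=\tfrac{\sigma^2}{8}B_{yy}.
$$
Almost surely, for all sufficiently small $\varepsilon\in\{1,\frac12,\frac13,\dots\}$,
$$
\sup_{0\le t\le T_0\varepsilon^{-2}}\|u(t)-U(t)\|_\infty\le\varepsilon^{7/6-\gamma}.
$$

Next take initial data of the same form with amplitude $\varepsilon^2$, and keep $\beta$ fixed as $\varepsilon\to0$. Let $U^{\rm KdV}$ be (1.4) with $\delta=\varepsilon^2$, $a=1/24$, $\nu=0$, and $n/2$ in place of $\tau_n$.

**Corollary 3 (the threshold for KdV).** If $(A_0,B_0)\neq0$, then
$$\varepsilon^{-2}\sup_{0\le t\le T_0\varepsilon^{-3}}\|u(t)-U^{\rm KdV}(t)\|_\infty\to0\quad\text{in probability}$$
if and only if $\sigma^2/\varepsilon\to0$. In the other regimes:

- If $\sigma^2/\varepsilon\to8\nu\in(0,\infty)$, the profiles follow the KdV–Burgers equations (1.3) with $a=1/24$.
- If $\sigma^2/\varepsilon\to\infty$, they follow the heat equation $A_T=\frac18A_{yy}$ in the time variable $T=\sigma^2\varepsilon^2t$.

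### 1.3 Method

We use the idea of Wayne and Wright [WW]. They correct a pair of one-way waves by solving a linear equation driven by those waves. The part of the correction that travels against its source stays small, because it crosses the source quickly. A modified energy then controls the remaining error.

Here the driven linear equation is the random harmonic chain itself, and every site is a source of counter-propagating waves. These waves carry away a fixed fraction of the energy, so they are not small in $\ell^2$. We show that they are small in $\ell^\infty$, which is enough to control their nonlinear interactions. The main step is Lemma 7, a square-function version of the crossing estimate of [WW] that applies to multiply scattered waves.

## 2. Preliminaries

Fix a small $\kappa>0$, to be chosen in terms of $\gamma$. Put
$$
\eta=\varepsilon\delta,\qquad \mathcal N=\delta\varepsilon^{-1/2},\qquad \Omega=\varepsilon^{1-\kappa},\qquad L=\lceil C_0/\eta\rceil,
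$$
where $C_0$ is large in terms of $M$ and $T_0$. The quantity $\mathcal N$ is the $\ell^2$ size of the data. Constants in $\lesssim$ are deterministic and uniform in $\varepsilon$, $\delta$ and the distribution. We often use
$$
\varepsilon^2\lesssim\delta\lesssim\varepsilon,\qquad \sigma\lesssim1,\qquad \sigma^2\varepsilon\lesssim\delta,\qquad \sigma^2\varepsilon^2L\lesssim1 .
$$
A quantity is *negligible* if it is $O(\varepsilon^K)$ for every $K$.

We use a variant of the stochastic domination notation from random matrix theory. For random $X$ and deterministic $Y$, write $X\prec Y$, or $X=O_\prec(Y)$, if
$$\|X\|_{L^p(\mathbb P)}\le C_p\,\varepsilon^{-C'\kappa}\,Y$$
for every $p<\infty$ and all $\varepsilon\le\varepsilon_0(p)$. Here $C'$ is an absolute constant, independent of $p$ and $\kappa$. Such bounds are always uniform in indices and frequencies.

By Hölder's and Minkowski's inequalities, these bounds can be multiplied, summed and integrated. By taking $p$ large, they pass to maxima over $\varepsilon^{-O(1)}$ indices. By Markov's inequality, $X\prec Y$ implies $|X|\le\varepsilon^{-(C'+1)\kappa}Y$ outside an event of negligible probability. We also use Burkholder's inequality: for martingale differences $d_j$ and $p\ge2$,
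$$\Big\|\max_m\Big|\sum_{j\le m}d_j\Big|\Big\|_{L^p}\le C_p\Big\|\Big(\sum_j|d_j|^2\Big)^{1/2}\Big\|_{L^p}.$$

**The equation.** The conserved energy $\sum(\frac12m_jp_j^2+V_j(q_j))$ is comparable to $\|u\|_2^2$ near zero, and $\mathcal N\lesssim\varepsilon^{1/2}$. Data of size $O(\mathcal N)$ therefore give global solutions with $\|u(t)\|_2\lesssim\mathcal N$. For these solutions, (1.1) reads
$$
\partial_t\Phi_n(u_n)+(Du)_n=0,\qquad (Du)_n=u_{n+1}-u_{n-1}, \tag{2.1}
$$
where $\Phi_{2j}(u)=m_ju$ and $\Phi_{2j+1}=(V_j')^{-1}$. The functions $\Phi_n$ are uniformly $C^3$ near zero, and
$$
\Phi_n'(u)=\rho_n-2b_nu+O(u^2),\qquad b_{2j}=0,\quad b_{2j+1}=\beta_j .
$$
The operator $D$ is skew-adjoint on $\ell^2$, and $\mathcal L=\rho^{-1}D$ is skew-adjoint on $\ell^2$ with weight $\rho$. The variables $\xi_n=\rho_n-1$ are independent, centered and bounded by $M\sigma$. Their variances $\sigma_n^2$ satisfy $\sigma_n^2+\sigma_{n+1}^2=\sigma^2$.

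**Lemma 4.** On bounded intervals of $T\ge0$, the solutions of (1.3) and all their $T$-derivatives are bounded in Schwartz space, uniformly for $a,\nu\ge0$ with $a+\nu$ in a compact subset of $(0,\infty)$ and $\beta$ bounded. In the supremum norm they are Lipschitz functions of $(a,\nu,\beta)$.

*Proof.* Local existence follows from the classical energy method (see [BS]), so we give the uniform a priori bounds for $A$. In this proof $\|\cdot\|$ is the norm of $L^2(\mathbb R)$. We have
$$\tfrac{d}{dT}\|A\|^2=-2\nu\|A_y\|^2,\qquad \tfrac d{dT}\|A\|_{H^s}^2\lesssim\|A_y\|_{L^\infty}\|A\|_{H^s}^2. \tag{2.2}$$

Suppose first that $\nu\gtrsim1$. Then $\int\|A\|_{L^\infty}^2dT\lesssim1$ and
$$\tfrac d{dT}\|A_y\|^2+\nu\|A_{yy}\|^2\lesssim\|A\|_{L^\infty}^2\|A_y\|^2 .$$
Hence $\int\|A_y\|_{L^\infty}dT\lesssim1$.

Otherwise $a\gtrsim1$. With $b=\beta/a$, consider the KdV invariants
$$I_1=\int A_y^2-\tfrac b3A^3,\qquad I_2=\int A_{yy}^2-\tfrac{5b}3AA_y^2+\tfrac{5b^2}{36}A^4 .$$
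Only the viscous term contributes to their derivatives. The Gagliardo–Nirenberg inequalities give
$$\dot I_1\le\nu\big(-2\|A_{yy}\|^2+C\|A_{yy}\|^{5/4}\big),\qquad \dot I_2\le\nu\big(-2\|A_{yyy}\|^2+C\|A_{yyy}\|^{3/2}+C\big).$$
Both right sides are bounded above, and this bounds $A$ in $H^2$.

In either case, (2.2) bounds every $H^s$ norm. The weighted energies $J_{k,s}=\sum_{l\le s}\int\langle y\rangle^k(\partial_y^lA)^2$ satisfy $\dot J_{k,s}\lesssim J_{k,s}+J_{k-1,s+1}$, so they are bounded by induction on $k$. The equation bounds the $T$-derivatives. An $H^1$ energy estimate for the difference of two solutions gives the Lipschitz dependence. Finally, $B(-y,T)$ solves the same equation as $A$. ∎

## 3. The Green's function of the random harmonic chain

Let $\lambda=\eta+i\omega$. For an interval $I\subset[-L,L]$, let $G_I(n,k)$ be the kernel of
$$\big(\lambda(1+\xi\mathbf 1_I)+D\big)^{-1}$$
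on $\ell^2(\mathbb Z)$. Conjugation by $(-1)^n$ turns $D$ into its transpose, so
$$G_I(n,k)=(-1)^{n-k}G_I(k,n). \tag{3.1}$$
Define
$$
P(\lambda)=\lambda-\frac{\sigma^2\lambda^2}{8}-\frac{\lambda^3}{24},\qquad G^*(n,k)=\tfrac12e^{-(\tau_n-\tau_k)P(\lambda)}\quad(n\ge k),
$$
and extend $G^*$ to $n<k$ by the rule (3.1). Note that $\operatorname{Re}P\ge0$ on the strip $0\le\operatorname{Re}\lambda\le\eta$.

**Proposition 5.** We have
$$
\max_{|n|,|k|\le L}\ \sup_{|t|\le2t_*}\Big|\int_{-\Omega}^{\Omega}e^{i\omega t}\,\big(G_{[-L,L]}-G^*\big)(n,k)\,d\omega\Big|\prec\varepsilon\delta^{1/2}.
$$

In the rest of this section, $|\omega|\le\Omega$, so $\lambda\prec\varepsilon$. Put
$$\theta=\operatorname{arcsinh}(\lambda/2),\qquad z=e^{-\theta},\qquad g=(4+\lambda^2)^{-1/2}.$$
Both $\theta$ and $g\lambda$ are imaginary when $\lambda$ is small and imaginary. Hence $0<\operatorname{Re}\theta\lesssim\eta$ and $|\operatorname{Re}(g\lambda)|\lesssim\eta$. In particular, $|z|^{\pm L}\lesssim1$. Direct substitution gives
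$$G_\emptyset(n,k)=gz^{n-k}\quad(n\ge k),\qquad G_\emptyset(n,k)=g(-z)^{k-n}\quad(n\le k). \tag{3.2}$$

### 3.1 An a priori bound

**Lemma 6.** $G_I(n,k)\prec1$.

*Proof.* Let $f=G_I(\cdot,k)$. Pairing its equation with $f$ and taking real parts gives
$$\eta\|f\|_2^2\le M|f_k|. \tag{3.3}$$
For $j\ne k$, the vector $(f_j,f_{j+1})$ is obtained from $(f_{j-1},f_j)$ by applying
$$\mathsf T_j=\begin{pmatrix}0&1\\1&-\lambda(1+\xi_j\mathbf 1_I(j))\end{pmatrix}.$$
The mean $\mathsf T$ of this matrix has eigenvalues $z$ and $-1/z$, with uniformly independent eigenvectors. Thus $\|\mathsf T^{j}\|\lesssim1$ for $|j|\le L$.

Let $\ell=\lceil\varepsilon^{3\kappa}/\eta\rceil$. For any $m$, the matrices $\mathsf M_j=\mathsf T^{-j}\mathsf T_{m+j}\cdots\mathsf T_{m+1}$, $0\le j\le\ell$, form a martingale with increments $O(\sigma\Omega\|\mathsf M_{j-1}\|)$. By Burkholder's inequality, $X=\max_{j\le\ell}\|\mathsf M_j\|$ satisfies
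$$\|X\|_{L^p}\le1+C_p\,\sigma\Omega\,\ell^{1/2}\|X\|_{L^p}.$$
Since $\sigma\Omega\ell^{1/2}\lesssim\varepsilon^{\kappa/2}$, we get $X\prec1$. The determinants have modulus one, so the inverse products obey the same bound.

Now transport $f$ over the $\ell$ sites next to $n$, on the side away from $k$, and average. This gives
$$|f_n|^2\le X_n\,\ell^{-1}\|f\|_2^2\le MX_n(\eta\ell)^{-1}|f_k|,\qquad X_n\prec1 .$$
Taking $n=k$ shows that $f_k\prec1$. The general case follows. ∎

### 3.2 Counter-propagating waves

Let $j$ range over an interval in $[-L,L+1]$. Call a sequence of random functions $F_j(\omega)$ *slow* if
$$F_j\prec1,\qquad F_j-F_{j'}\prec(\eta|j-j'|)^{1/2}.$$
Products of slow sequences are slow. Call $F_j$ *predictable* if it depends only on $(\xi_l)_{l<j}$. Since $\sigma^2\varepsilon^2\lesssim\eta$, Burkholder's inequality shows that $F_j$ is slow whenever
$$
F_j\prec1,\qquad F_{j+1}-F_j=\xi_jH_j+O_\prec(\eta),\qquad H_j\prec\varepsilon\ \text{ predictable}. \tag{3.4}
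$$

**Lemma 7.** If $F_j$ is slow and $d\in\{2,4\}$, then
$$\sum_j\Big|\int_{-\Omega}^\Omega z^{dj}F_j(\omega)\,d\omega\Big|^2\prec\varepsilon .$$

*Proof.* Shift the index so that $0\le j\le m\lesssim L$, and absorb the slow factor $|z|^{dj}$ into $F_j$. The phase $\phi(\omega)=\operatorname{Im}\theta$ has derivative close to $1/2$. A change of variables and Bessel's inequality give, for every $f$,
$$\sum_{j\in\mathbb Z}\Big|\int_{-\Omega}^\Omega e^{-idj\phi}f\,d\omega\Big|^2\lesssim\int_{-\Omega}^\Omega|f|^2d\omega. \tag{3.5}$$

We use a dyadic decomposition, as in the Rademacher–Menshov theorem. With $j_s=2^s\lfloor j/2^s\rfloor$,
$$F_j=F_0+\sum_{s\ge0,\ 2^s\le m}(F_{j_s}-F_{j_{s+1}}).$$
By (3.5), the term $F_0$ contributes $O_\prec(\Omega)$ to the sum of squares.

For fixed $s$, the difference $F_{j_s}-F_{j_{s+1}}$ is constant in $j$ on each of $O(m2^{-s})$ blocks, and it is $O_\prec((\eta2^s)^{1/2})$. Applying (3.5) on each block, this level contributes
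$$O_\prec(m2^{-s}\cdot\Omega\,\eta2^s)=O_\prec(\varepsilon).$$
There are $O(\log(1/\varepsilon))$ levels, so the triangle inequality in $\ell^2$ finishes the proof. ∎

Call a random function $Y(\omega)$ *incoherent* if
$$\sup_{|t|\le\varepsilon^{-4}}\Big|\int_{-\Omega}^\Omega e^{i\omega t}Y\,d\omega\Big|\prec\varepsilon\delta^{1/2}.$$
Since $\varepsilon\lesssim\delta^{1/2}$, every $Y\prec\varepsilon$ is incoherent.

**Lemma 8.** Let $F_j$ be slow, let $d\in\{2,4\}$, and let $s_j=\pm1$ be deterministic. Then $\sum_js_j(\lambda\xi_j)^2z^{dj}F_j$ is incoherent. If $F_j$ is also predictable, then $\sum_js_j\lambda\xi_jz^{dj}F_j$ is incoherent.

*Proof.* Fix $t$, and absorb $e^{i\omega t}$ and powers of $\lambda/\varepsilon$ into $F_j$. By Cauchy–Schwarz and Lemma 7, the integral of the first sum is
$$O_\prec(\sigma^2\varepsilon^2L^{1/2}\varepsilon^{1/2})=O_\prec(\sigma\varepsilon^{3/2}).$$
The integral of the second sum is a martingale. By Burkholder's inequality and Lemma 7, it is also $O_\prec(\sigma\varepsilon^{3/2})$. Finally, $\sigma\varepsilon^{3/2}\lesssim\varepsilon\delta^{1/2}$.

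These bounds hold simultaneously on a grid of $t$ with spacing $\varepsilon^{10}$. They extend between grid points because the supremum of the $t$-derivative is at most $\Omega\int|Y|\,d\omega\prec\varepsilon^2L$, where $Y$ is the sum in question. ∎

### 3.3 Proof of Proposition 5

We switch on the scatterers one at a time. Fix $h\ge-L$ and write $G_j=G_{[h,j-1]}$, so that $G_h=G_\emptyset$. This kernel is predictable. The resolvent identity and Lemma 6 give
$$
G_{j+1}(n,k)=G_j(n,k)+G_j(n,j)G_j(j,k)\big[-\lambda\xi_j+(\lambda\xi_j)^2G_j(j,j)\big]+O_\prec(\sigma^3\varepsilon^3). \tag{3.6}
$$
The last terms sum to $O_\prec(L\sigma^3\varepsilon^3)=O_\prec(\varepsilon)$, which is incoherent.

**Step 1: slow amplitudes.** For $|k|\le L$ and $j\ge\max(h,k)$, define $\alpha_j(k)$, and for $j\ge h$ define $r_j$ and $\hat r_j$, by
$$G_j(j,k)=z^j\alpha_j(k),\qquad r_j=G_j(j,j)-g=(-z^2)^j\,\hat r_j .$$
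We claim that $\alpha_j(k)$ and $\hat r_j$ are slow.

The resolvent identity gives $G_{j+1}=G_\emptyset-G_\emptyset\mathcal TG_\emptyset$ for a matrix $\mathcal T$ supported in $[h,j]^2$. By (3.2), as functions of $n\ge j$, the quantity $G_{j+1}(n,k)$ is proportional to $z^n$, and $G_{j+1}(n,n)-g$ is proportional to $(-z^2)^n$. Therefore
$$\alpha_{j+1}(k)=z^{-j}G_{j+1}(j,k),\qquad \hat r_{j+1}=(-z^2)^{-j}\big(G_{j+1}(j,j)-g\big). \tag{3.7}$$
Now (3.6) and Lemma 6 verify (3.4), which proves the claim.

By (3.1), we may assume from now on that $k\le n$.

**Step 2: scatterers outside $[k,n]$.** For $j>n$,
$$G_j(n,j)G_j(j,k)=(-1)^{n-j}z^{2j}\alpha_j(n)\alpha_j(k),\qquad G_j(j,j)=g+(-z^2)^j\hat r_j .$$
Sum (3.6) over $n<j\le L$. Lemma 8 applies to each explicit term, so $G_{[h,L]}(n,k)-G_{[h,n]}(n,k)$ is incoherent for every $h\le k$.

The same argument with the order of the sites reversed adds scatterers on the left of $k$. Hence $G_{[-L,L]}(n,k)-G_{[k,n]}(n,k)$ is incoherent.

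**Step 3: scatterers inside $[k,n]$.** Take $h=k$. For $k\le j\le n+1$, put
$$Q_j=\alpha_j(k)\exp\Big(g\lambda\sum_{l=k}^{j-1}\xi_l+\frac{(g\lambda)^2}2\sum_{l=j}^n\sigma_l^2\Big).$$
The exponential is bounded, because $|\operatorname{Re}(g\lambda)|\lesssim\eta$ and $\operatorname{Re}[(g\lambda)^2]\le C\eta^2$. Thus $Q_j\prec1$, and $Q_j$ is predictable.

By (3.6) and (3.7),
$$\alpha_{j+1}(k)=\alpha_j(k)\big[1-\lambda\xi_j(g+r_j)+(\lambda\xi_j)^2(g+r_j)^2\big]+O_\prec(\sigma^3\varepsilon^3).$$
Expanding the exponential to second order, we obtain
$$
Q_{j+1}-Q_j=Q_j\Big[-\lambda\xi_jr_j+(\lambda\xi_j)^2(gr_j+r_j^2)+\frac{(g\lambda)^2}{2}(\xi_j^2-\sigma_j^2)\Big]+O_\prec(\sigma^3\varepsilon^3).
$$
In particular, $Q_j$ is slow by (3.4).

Sum this identity over $j$. Lemma 8 applies to every term containing $r_j$. The terms containing $\xi_j^2-\sigma_j^2$ form a martingale of size $O_\prec(\sigma^2\varepsilon^2L^{1/2})=O_\prec(\varepsilon)$. Hence $Y=z^n(Q_{n+1}-Q_k)$ is incoherent. Also $Y\prec1$.

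Let $\Xi=\sum_{l=k}^n\xi_l$. Then $|\Xi|\lesssim L$ surely, and $\Xi\prec\sigma L^{1/2}\lesssim\varepsilon^{-1}$. By (3.7),
$$
G_{[k,n]}(n,k)=g\exp\Big(-(n-k)\theta-g\lambda\Xi+\frac{(g\lambda)^2}2\sum_{l=k}^n\sigma_l^2\Big)+Ye^{-g\lambda\Xi}. \tag{3.8}
$$
We have $e^{-g\lambda\Xi}=e^{-i\omega\Xi/2}+O_\prec(\delta)$. The factor $e^{-i\omega\Xi/2}$ only shifts $t$ by $O(L)$, and $L\lesssim\varepsilon^{-3}$. Since the definition of incoherence contains a supremum over $|t|\le\varepsilon^{-4}$, the last term of (3.8) satisfies the required bound.

For the first term, put $x=(n-k)/2$ and use
$$
\theta=\frac\lambda2-\frac{\lambda^3}{48}+O(|\lambda|^5),\qquad g=\frac12+O(|\lambda|^2),
$$
$$
\sum_{l=k}^n\sigma_l^2=\sigma^2(x+O(1)),\qquad \tau_n-\tau_k=x+\frac\Xi2+O(\sigma).
$$
The exponent in (3.8) is then
$$-xP(\lambda)-\tfrac12\lambda\Xi+O_\prec(\varepsilon)=-(\tau_n-\tau_k)P(\lambda)+O_\prec(\varepsilon),$$
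where we used $P(\lambda)-\lambda\prec\eta$. The real parts of both exponents are bounded above. So the first term of (3.8) equals $G^*(n,k)+O_\prec(\varepsilon)$. Taking the maximum over $n$ and $k$ completes the proof. ∎

## 4. The approximate solution

Choose $\chi\in C_c^\infty((-1/\varepsilon,\,t_*+1/\varepsilon))$ with $\chi=1$ near $[0,t_*]$ and $|\chi^{(l)}|\lesssim\varepsilon^l$. Choose $\psi\in C_c^\infty((-1,1))$ equal to one near zero. Put
$$\tilde A(y,T)=\psi(\varepsilon^\kappa y)A(y,T+\delta),$$
and define $\tilde B$ in the same way. These functions are defined for $T\ge-\delta$, obey the bounds of Lemma 4, and solve (1.3) up to negligible errors. For $T\ge0$ they differ from $A$ and $B$ by $O(\delta)$. Set
$$
\mathcal A(\tau,t)=\delta\tilde A(\varepsilon(\tau-t),\eta t),\qquad \mathcal B(\tau,t)=\delta\tilde B(\varepsilon(\tau+t),\eta t),
$$
$$\tilde U_n(t)=\mathcal A(\tau_n,t)+(-1)^{n+1}\mathcal B(\tau_n,t).$$
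Then $\|\tilde U-U\|_\infty\lesssim\delta^2$ on $[0,t_*]$.

Our approximate solution is the solution $W$ of the driven linear chain
$$\rho\,\partial_tW+DW=S:=S^++S^-,\qquad W=0\ \text{ for }t\le-1/\varepsilon, \tag{4.1}$$
where
$$
S_n^+=\big[\chi'\mathcal A+b_n\chi\,\partial_t(\mathcal A^2)\big](\tau_n,t),\qquad S_n^-=(-1)^{n+1}\big[\chi'\mathcal B+b_n\chi\,\partial_t(\mathcal B^2)\big](\tau_n,t).
$$
The terms with $\chi'$ create the initial data. The other terms are the self-interactions of the two pulses.

The source is supported in $|n|\le L/2$. For every $l$,
$$
\|\partial_t^lS(t)\|_2\lesssim\varepsilon^l\mathcal N\big(\eta+\varepsilon\mathbf 1_{\operatorname{supp}\chi'}(t)\big),\qquad \sum_n\int|\partial_t^lS_n|\,dt\lesssim\varepsilon^{l-1}\delta. \tag{4.2}
$$
The linear energy estimate, together with a direct computation for $\tilde U$, gives
$$\|\partial_t^lW\|_2+\|\partial_t^l\tilde U\|_2\lesssim\varepsilon^l\mathcal N\qquad\text{on }[0,t_*]. \tag{4.3}$$

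We also need finite speed of propagation. The operator $\mathcal L$ couples only nearest neighbors and has norm at most $2M$. In the power series of $e^{-t\mathcal L}$, the terms of order at least $R$ have total norm at most
$$\sum_{l\ge R}\frac{(2Mt)^l}{l!}\le e^{6Mt-R}. \tag{4.4}$$

**Proposition 9.** For $l=0,1$,
$$\sup_{0\le t\le t_*}\|\partial_t^l(W-\tilde U)\|_\infty\prec\varepsilon^l\delta^{3/2}.$$

*Proof.* **Step 1: replacing the Green's function.** By (4.4), with $C_0$ large, $W$ and $\partial_tW$ are negligible in $\ell^2(|n|>L)$ on $[0,t_*]$. They also change negligibly if we set $\xi=0$ outside $[-L,L]$. Since $\tilde U_n=0$ for $|n|>L$, it suffices to consider $|n|\le L$.

Let $\hat S_k(\lambda)=\int e^{-\lambda s}S_k(s)\,ds$. Up to a negligible error,
$$W_n(t)=\frac1{2\pi}\sum_k\int_{\mathbb R}e^{\lambda t}\,G_{[-L,L]}(n,k)\,\hat S_k(\lambda)\,d\omega .$$
Define $W^*$ by the same formula with $G^*$.

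The frequencies $|\omega|>\Omega$ contribute negligibly to both expressions. This follows from (4.2) with $l$ large, the bound $|G_I|\le M/\eta$ from (3.3), and $|G^*|\le1/2$. For $|\omega|\le\Omega$, integrate in $\omega$ first. Proposition 5 and (4.2) give
$$\sup_{|n|\le L,\ 0\le t\le t_*}|\partial_t^l(W_n-W_n^*)|\prec\varepsilon\delta^{1/2}\cdot\varepsilon^{l-1}\delta=\varepsilon^l\delta^{3/2}.$$

Shift the contour in $W^*$ to $\operatorname{Re}\lambda=0$, and write $P=P(\partial_t)$. The contribution of $S^+$ to $W_n^*$ is
$$
\frac12\sum_{k\le n}e^{-(\tau_n-\tau_k)P}S_k^++\frac12\sum_{k>n}(-1)^{n-k}e^{-(\tau_k-\tau_n)P}S_k^+. \tag{4.5}
$$
We show that this equals $\chi\mathcal A(\tau_n,\cdot)$ within the required error. The reflection $f_n\mapsto(-1)^{n+1}f_{-n}$ gives the corresponding statement for $S^-$.

**Step 2: a Duhamel formula in $\tau$.** For functions of $t$, let
$$\|f\|_*^2=\varepsilon\sum_{l=0}^2\varepsilon^{-2l}\int|\partial_t^lf|^2dt .$$
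This norm controls $\sup|f|+\varepsilon^{-1}\sup|\partial_tf|$. For $s\ge0$, the operator $e^{-sP}$ is a contraction in it.

Put $F_1=\chi'\mathcal A$ and $F_2=\chi\,\partial_t(\mathcal A^2)$, so that $S_k^+=F_1(\tau_k)+b_kF_2(\tau_k)$. On $\mathcal A$ we have $\partial_t=-\varepsilon\partial_y+\eta\partial_T$ and $\partial_\tau+\partial_t=\eta\partial_T$. Equation (1.3) therefore gives
$$(\partial_\tau+P)(\chi\mathcal A)=F_1+\tfrac\beta2F_2+F_3,$$
where
$$|\partial_t^lF_3|\lesssim\varepsilon^l\delta^2\big(\eta+\varepsilon\mathbf 1_{\operatorname{supp}\chi'}(t)\big)\langle\varepsilon(\tau-t)\rangle^{-2}.$$
All these functions are supported in $|\tau|\lesssim1/\eta$. Thus
$$\chi\mathcal A(\tau_n,\cdot)=\int_{-\infty}^{\tau_n}e^{-(\tau_n-\tau)P}\big(F_1+\tfrac\beta2F_2+F_3\big)(\tau)\,d\tau. \tag{4.6}$$
The same differentiation rules give
$$
\begin{gathered}
\int\big(\|F_1\|_*+\|F_2\|_*\big)d\tau\lesssim\delta,\qquad \int\|F_3\|_*\,d\tau\lesssim\delta^2,\\
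\int\|(\partial_\tau\pm P)F_1\|_*\,d\tau\lesssim\varepsilon\delta,\qquad \int\|(\partial_\tau+P)F_2\|_*\,d\tau\lesssim\eta\delta .
\end{gathered}\tag{4.7}
$$

**Step 3: comparing sums and integrals.** Let $\boldsymbol\delta_\tau$ denote a unit point mass. On $[\tau_{-L},\tau_L]$, consider the measures
$$\mu_1=\tfrac12\sum_k\boldsymbol\delta_{\tau_k}-d\tau,\qquad \mu_2=\tfrac12\sum_k b_k\boldsymbol\delta_{\tau_k}-\tfrac\beta2\,d\tau,\qquad \mu_3=\tfrac12\sum_k(-1)^k\boldsymbol\delta_{\tau_k}.$$
Apply Burkholder's inequality to the sums of $\xi_k$ and of $\beta_j-\beta$ over the $O(L^2)$ intervals of indices. Simultaneously for all intervals $I$, this gives
$$|\mu_1(I)|\prec1+\sigma|I|^{1/2},\qquad|\mu_2(I)|\prec1+|I|^{1/2},\qquad|\mu_3(I)|\le1. \tag{4.8}$$
Cutting a half-line $J$ into intervals of length $\ell$ and integrating by parts on each, we get
$$
\Big\|\int_JH\,d\mu\Big\|_*\lesssim\sup_{|I|\le\ell}|\mu(I)|\int_J\big(\ell^{-1}\|H\|_*+\|\partial_\tau H\|_*\big)d\tau. \tag{4.9}
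$$

Use (4.9) on $J=(-\infty,\tau_n]$ with $H=e^{-(\tau_n-\tau)P}F_1$, $\mu=\mu_1$ and $\ell=1/\varepsilon$. Use it again with $F_2$, $\mu_2$ and $\ell=1/\eta$. By (4.7), the first sum in (4.5) differs from (4.6), in the norm $\|\cdot\|_*$, by
$$O_\prec\big((1+\sigma\varepsilon^{-1/2})\varepsilon\delta+\eta^{1/2}\delta+\delta^2\big)=O_\prec(\delta^{3/2}).$$
In the second sum in (4.5), the terms with $F_1$ contribute $O(\varepsilon\delta)$. This follows from (4.9) with $\mu=\mu_3$ and $\ell=1/\varepsilon$.

**Step 4: the crossing estimate.** It remains to bound the terms with $F_2$ in the second sum. We have $F_2(\tau_k,t)=\varepsilon\delta^2f_k(\varepsilon(t-\tau_k))$, where the $f_k$ are bounded in Schwartz space.

The operator $e^{-sP}$ translates $t$ by $s$ and applies to $f_k$ the Fourier multiplier $\exp(-\eta s(\nu\omega^2+ia\omega^3))$. For $0\le\eta s\lesssim1$, these multipliers are uniformly bounded on Schwartz space. Taking $s=\tau_k-\tau_n$, the $l$-th time derivative of the remaining sum is at most
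$$C\varepsilon^{l+1}\delta^2\sum_k\langle\varepsilon(t+\tau_n-2\tau_k)\rangle^{-2}\lesssim\varepsilon^l\delta^2 .$$
This completes the proof. ∎

## 5. Proof of Theorem 1(a)

From now on we work on the event where Proposition 9, (4.8) and the bound (6.1) below hold with a loss of $\varepsilon^{-C'\kappa}$. Its complement has negligible probability. On this event, $X\prec Y$ denotes the deterministic inequality $|X|\le\varepsilon^{-C'\kappa}Y$, with $C'$ absolute. We take $\kappa$ so small that all the resulting losses are at most $\varepsilon^{-\min(\gamma,1)/100}$. In particular, Proposition 9 gives
$$\|W\|_\infty\lesssim\delta,\qquad\|\partial_tW\|_\infty\lesssim\eta\qquad\text{on }[0,t_*]. \tag{5.1}$$

Our modified energy is the relative entropy of Dafermos and DiPerna. Closely related energies are used in [SW, GMWZ, MW2].

**Lemma 10.** Let $u,w\in C^1([0,t_*];\ell^2)$ be sufficiently small in $\ell^\infty$. Suppose that $u$ solves (2.1), that $\partial_t\Phi(w)+Dw=R$, and that $\|\partial_tw\|_\infty\lesssim\eta$. Then
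$$\sup_{[0,t_*]}\|u-w\|_2\lesssim\|u(0)-w(0)\|_2+\int_0^{t_*}\|R\|_2\,dt .$$

*Proof.* Let $\Psi_n'=\Phi_n$, and put
$$H=\sum_n\big[\Psi_n(w_n)-\Psi_n(u_n)-\Phi_n(u_n)(w_n-u_n)\big].$$
Then $H$ is comparable to $\|u-w\|_2^2$. Since $D$ is skew-adjoint,
$$\dot H=\sum_n\big[\Phi_n(w_n)-\Phi_n(u_n)-\Phi_n'(w_n)(w_n-u_n)\big]\partial_tw_n+\langle w-u,R\rangle .$$
Thus $\dot H\lesssim\eta H+\|R\|_2H^{1/2}$. Apply Gronwall's inequality, using $\eta t_*=T_0$. ∎

**The residual of $W$.** On $[0,t_*]$ we have $\chi=1$, and $b_n$ vanishes for even $n$. By (4.1),
$$R:=\partial_t\Phi(W)+DW=-b\,\partial_t\big[2\mathcal A\mathcal B+(W-\tilde U)(W+\tilde U)\big]+O(W^2|\partial_tW|).$$
We bound the three terms in $\ell^2$.

- The two pulses separate, so $\|\partial_t(\mathcal{AB})\|_2\lesssim\eta\mathcal N\langle\varepsilon t\rangle^{-2}$.
- In the second term, bound $W-\tilde U$ and its derivative in $\ell^\infty$ by Proposition 9, and the other factor in $\ell^2$ by (4.3). The result is $O_\prec(\eta\delta^{1/2}\mathcal N)$.
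- The last term is $O(\eta\delta\mathcal N)$, by (5.1) and (4.3).

Hence
$$\int_0^{t_*}\|R\|_2\,dt\prec\delta^{1/2}\mathcal N. \tag{5.2}$$

**The initial data.** Define the deterministic sequence
$$u^0_{2j}=\delta(A_0-B_0)(\varepsilon j),\qquad u^0_{2j+1}=\delta(A_0+B_0)(\varepsilon j).$$
The hypothesis of the theorem gives
$$\|u(0)-u^0\|_2\lesssim\zeta+\delta\mathcal N. \tag{5.3}$$

For $t\le0$, the source is supported in $|n|\lesssim\varepsilon^{-1-\kappa}$. By (4.4), $W(0)$ is negligible in $\ell^2$ outside an interval $|n|\le C\varepsilon^{-1-\kappa}$, and so is $u^0$. Inside that interval, Proposition 9 and (4.8) give
$$|W_n(0)-u_n^0|\le|W_n(0)-\tilde U_n(0)|+C\delta\big(\varepsilon+\varepsilon|\tau_n-n/2|\big)\prec\delta^{3/2}.$$
Therefore
$$\|W(0)-u^0\|_2\prec\delta^{1/2}\mathcal N. \tag{5.4}$$

Lemma 10 and (5.2)–(5.4) yield $\|u-W\|_2\le O_\prec(\delta^{1/2}\mathcal N)+C\zeta$. Part (a) follows with $Z=W-U$ and $E=u-W$. ∎

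## 6. Proof of Theorem 1(b)

When $\sigma$ is of order one, the $\ell^2$ bound on $E$ is too large to give a useful pointwise bound. Moreover, $\partial_t^2u$ is not of long-wave size, even initially, because $\rho$ is rough. Following the regularization idea of Bona and Smith [BS], we compare $u$ with an exact solution whose data are adapted to $\mathcal L$.

**Step 1: adapted data.** Let $h=Du^0$, so that $\|h\|_2\lesssim\varepsilon\mathcal N$ and $\|Dh\|_2\lesssim\varepsilon^2\mathcal N$. Put
$$\Lambda=\varepsilon\delta^{-1/3},\qquad w=(\Lambda+D)^{-1}(\xi h).$$
The convolution kernel of $(\Lambda+D)^{-1}$ has squared $\ell^2$ norm
$$\frac1{2\pi}\int_{-\pi}^\pi\frac{dk}{\Lambda^2+4\sin^2k}\lesssim\Lambda^{-1}.$$
Since $h$ is deterministic, Burkholder's inequality for each $w_n$, followed by Minkowski's inequality, gives
$$\|w\|_2\prec\sigma\Lambda^{-1/2}\varepsilon\mathcal N\lesssim\delta^{2/3}\mathcal N. \tag{6.1}$$

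By construction, $\mathcal L(u^0+w)=h-\Lambda\rho^{-1}w$. Let $\Pi$ be the spectral projection of $i\mathcal L$ onto $[-\Lambda,\Lambda]$. It preserves real sequences. Put $v^0=\Pi(u^0+w)$. The spectral theorem gives
$$
\begin{aligned}
\|v^0-u^0\|_2&\lesssim\Lambda^{-2}\|\mathcal Lh\|_2+\|w\|_2\prec\delta^{2/3}\mathcal N,\\
\|\mathcal Lv^0\|_2&\lesssim\|h\|_2+\Lambda\|w\|_2\prec\varepsilon\mathcal N,\\
\|\mathcal L^2v^0\|_2&\lesssim\|\mathcal Lh\|_2+\Lambda^2\|w\|_2\prec\varepsilon^2\mathcal N .
\end{aligned}\tag{6.2}
$$
Let $v$ solve (2.1) with $v(0)=v^0$, and put $e=v-W$. Then $\|v\|_2\lesssim\mathcal N$. By Lemma 10, (5.2), (5.4) and (6.2),
$$\|e\|_2\prec\delta^{1/2}\mathcal N\qquad\text{on }[0,t_*]. \tag{6.3}$$

**Step 2: basic inequalities.** Telescoping $f_n^2$ on each sublattice, and using the skew-adjointness of $\mathcal L$, we have
$$\|f\|_\infty^2\lesssim\|f\|_2\|\mathcal Lf\|_2,\qquad\|\mathcal Lf\|_2^2\lesssim\|f\|_2\|\mathcal L^2f\|_2. \tag{6.4}$$
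Equation (2.1) and its time derivative give
$$\mathcal Lv=-\frac{\Phi'(v)}\rho v_t,\qquad\Big\|\mathcal L^2v-\frac{\Phi'(v)}\rho v_{tt}\Big\|_2\lesssim\|v\|_\infty\|v_t\|_2. \tag{6.5}$$
Whenever $\|v_t\|_2\prec\varepsilon\mathcal N$, (6.4) gives $\|v\|_\infty\prec\delta$, so the last expression in (6.5) is $O_\prec(\varepsilon^2\mathcal N)$. In particular, (6.2) implies
$$\|v_t(0)\|_2\prec\varepsilon\mathcal N,\qquad \|v_{tt}(0)\|_2\prec\varepsilon^2\mathcal N .$$

For $W$ we have $\mathcal LW=-W_t+\rho^{-1}S$ and $\mathcal L^2W=W_{tt}-\rho^{-1}S_t+\mathcal L\rho^{-1}S$. By (4.2), (4.3) and (5.1), there is a constant $C_1\ge1$ such that
$$\|\mathcal LW\|_\infty\le C_1\eta,\qquad\|\mathcal L^2W\|_2\lesssim\varepsilon^2\mathcal N\qquad\text{on }[0,t_*]. \tag{6.6}$$

**Step 3: propagation of regularity.** Suppose that $\|v_t\|_\infty\le4C_1\eta$ on $[0,t_1)$, where $0\le t_1\le t_*$. Differentiating (2.1) gives
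$$
\frac d{dt}\sum\Phi'(v)v_t^2=-\sum\Phi''(v)v_t^3,
$$
$$
\frac d{dt}\sum\Phi'(v)v_{tt}^2=-5\sum\Phi''(v)v_tv_{tt}^2-2\sum\Phi'''(v)v_t^3v_{tt}.
$$
By Gronwall's inequality, $\|v_t\|_2\prec\varepsilon\mathcal N$ and $\|v_{tt}\|_2\prec\varepsilon^2\mathcal N$ on $[0,t_1]$. By (6.5) and (6.6), $\|\mathcal L^2e\|_2\prec\varepsilon^2\mathcal N$ there. Interpolating with (6.3) by means of (6.4), we obtain
$$
\|\mathcal Le\|_2\prec\delta^{1/4}\varepsilon\mathcal N,\qquad\|\mathcal Le\|_\infty\prec\delta^{1/8}\eta,\qquad\|e\|_\infty\prec\delta^{11/8}. \tag{6.7}
$$
For small $\varepsilon$, it follows that $\|v_t\|_\infty\le2\|\mathcal Lv\|_\infty\le3C_1\eta$ on $[0,t_1]$. The assumption is vacuous for $t_1=0$. By continuity, this bound and (6.7) hold on all of $[0,t_*]$.

**Step 4: conclusion.** We can now apply Lemma 10 to the two exact solutions $u$ and $v$. By (5.3) and (6.2),
$$\|u-v\|_\infty\le\|u-v\|_2\le O_\prec(\delta^{2/3}\mathcal N)+C\zeta .$$
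Here $\delta^{2/3}\mathcal N=\delta^{5/3}\varepsilon^{-1/2}\lesssim\delta^{7/6}$. Since $u-U=(u-v)+e+Z$, part (b) follows. ∎

## 7. Optimality and the corollaries

*Proof of Theorem 1(c).* The conserved energy equals $(\frac12+o(1))\sum\rho_nu_n^2$. Write
$$m(T)=\|A(T)\|_{L^2}^2+\|B(T)\|_{L^2}^2 .$$
The intervals of length $\rho_n/2$ centered at $\tau_n$ tile the line, so sums with weight $\rho_n/2$ are Riemann sums in $\tau$. At $t=t_*$ the pulses are separated, and therefore
$$\sum\rho_nU_n(t_*)^2=2\mathcal N^2\big(m(T_0)+o(1)\big).$$
Burkholder's inequality gives $\sum\xi_n(u^0_n)^2\prec\varepsilon^{1/2}\mathcal N^2$. After discarding another event of negligible probability, we get
$$\sum\rho_nu_n(0)^2=2\mathcal N^2\big(m(0)+o(1)\big).$$
By (2.2) and Lemma 4, $m(0)-m(T_0)\gtrsim1$. Energy conservation now implies $\|u(t_*)-U(t_*)\|_2\gtrsim\mathcal N$.

Both $W$ and $U$ are negligible outside $[-L,L]$, and $\|u-W\|_2=o(\mathcal N)$. Hence the mean square of $u(t_*)-U(t_*)$ over $[-L,L]$ is at least a constant times $\mathcal N^2/L\gtrsim\delta^3$. Covering $[-L,L]$ by intervals of $\lceil1/\varepsilon\rceil$ sites proves (c). ∎

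*Proof of Corollary 2.* After enlarging $M$, the choice $\delta=\varepsilon$ satisfies (1.2), with $\nu=\sigma^2/8$ and $a=\varepsilon/24$. By Lemma 4, replacing $a$ by zero changes $U$ by $O(\varepsilon^2)$. Apply Theorem 1(b) with $N=2$ and $\gamma/2$ in place of $\gamma$, and use the Borel–Cantelli lemma. ∎

*Proof of Corollary 3.* By passing to subsequences, it suffices to treat three cases. By reflection, we may assume $A_0\ne0$.

*Case $\sigma^2/\varepsilon\to0$.* Take $\delta=\varepsilon^2$, so that $\nu\to0$. Kolmogorov's inequality shows that $\varepsilon\max_{|n|\le L}|\tau_n-n/2|\to0$ in probability, since $\varepsilon^2\sigma^2L\to0$. Theorem 1(b) and Lemma 4 give the KdV approximation.

*Case $\sigma^2/\varepsilon\to8\nu\in(0,\infty)$.* The same two results give the KdV–Burgers limit. At $t=T_0\varepsilon^{-3}$, consider
$$\tfrac12\varepsilon^{-3}\sum_{|n/2-t|\le K/\varepsilon}\rho_nu_n^2 .$$
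For fixed $K$, this is at most $\|A(T_0)\|_{L^2}^2+o(1)$, and $\|A(T_0)\|_{L^2}<\|A_0\|_{L^2}$. KdV conserves the $L^2$ norm. So, by the law of large numbers, the same expression for $U^{\rm KdV}$ converges in probability to a limit that tends to $\|A_0\|_{L^2}^2$ as $K\to\infty$. The KdV approximation therefore fails.

*Case $\sigma^2/\varepsilon\to\infty$.* Take $\delta=\sigma^2\varepsilon$ and $s=\varepsilon^2/\delta\to0$. The pair $(q,p)/s$ has amplitude $\delta$ and solves the chain with potentials $s^{-2}V_j(s\,\cdot)$. These potentials satisfy (H), with $s\beta$ in place of $\beta$. Since $a\to0$, $s\beta\to0$ and $\nu=1/8$, Theorem 1(b) and Lemma 4 give the heat equation.

For fixed $T$, at the time $t=T/(\sigma\varepsilon)^2=o(\varepsilon^{-3})$, we then have $\varepsilon^{-2}\|u\|_\infty\le CT^{-1/2}+o(1)$, with $C$ independent of $T$. At the same time, $\varepsilon^{-2}\|U^{\rm KdV}\|_\infty\ge\|A_0\|_{L^\infty}-o(1)$. Choosing $T$ large shows that the KdV approximation fails. ∎
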